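\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\op{\operatorname}
\newcommand\an{{\op{an}}}
\newcommand\red{{\op{red}}}
\newcommand\Ann{\op{Ann}}
\newcommand\Del{\op{Del}}
\newcommand\Hom{\op{Hom}}
\newcommand\NS{\op{NS}}
\newcommand\Pic{\op{Pic}}
\newcommand\Spec{\op{Spec}}
\newcommand\val{\op{val}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
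\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\tG}{{\tilde G}}
\newcommand{\tK}{{\tilde K}}
\newcommand{\tP}{{\tilde P}}
\newcommand{\tQ}{{\tilde Q}}
\newcommand{\tR}{{\tilde R}}

\begin{document}

\title[Relative compactification]{Relative compactification of arbitrary N\'eron models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Dedekind scheme, $(A,L)$ a polarized abelian variety over its function field and $\cG$ the N\'eron model of $A$. With no hypothesis on the reduction or on the residue fields, we embed $\cG$ equivariantly as the smooth locus of a projective $S$-scheme $P$, so that a power of $L$ extends to an ample sheaf on $P$ which is cubical on $\cG$. One can take $P$ Cohen--Macaulay, or else normal, and in either case regular wherever $A$ is tamely ramified. The normal case proves Mumford's conjecture on good completions of N\'eron models in all characteristics. In every dimension $g\geq2$ we give a N\'eron model which has no compactification with boundary of codimension at least two.
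\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a Dedekind scheme, that is, an integral regular noetherian scheme of dimension one, and $K$ its function field. Let $A$ be an abelian variety of dimension $g$ over $K$, $L$ an ample invertible sheaf on $A$ and $\cG$ the N\'eron model of $A$ over $S$. Following Mitsui and Nakamura \cite{MN}, by a {\it relative compactification of $\cG$ extending $(A,L)$} we mean a triple $(P,i,\cN)$ consisting of
\begin{enumerate}
\item[(rc1)] an integral scheme $P$, proper and flat over $S$;
\item[(rc2)] an open immersion $i:\cG\to P$ which identifies the generic fibers;
\item[(rc3)] an $S$-ample invertible sheaf $\cN$ on $P$ extending a positive power of $L$.
\end{enumerate}

For semiabelian $\cG$, regular compactifications go back to K\"unnemann \cite{K98}. For totally degenerate semiabelian $\cG$ over a complete discrete valuation ring, the main theorem of \cite{MN} gives a compactification which has the properties (a)--(d) below and whose boundary $P\setminus i(\cG)$ has codimension two. Nakamura \cite{N24} extends this to all semiabelian $\cG$.

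For general $\cG$, the existence of a normal projective compactification on which $\cG$ acts is the conjecture GCNM of \cite[p.~318]{Lang}, attributed there to Mumford. Koll\'ar \cite[Cor.~4]{Kollar} proves it by minimal model theory when $S$ lies over a field of characteristic zero. If no action is required, there are semi-factorial compactifications \cite{Pepin} and Cohen--Macaulay ones \cite{Ces}.

We remove the hypotheses on the reduction and on the characteristic.

\begin{thm}\label{thm:main}
For every $(S,A,L)$ there is a relative compactification $(P,i,\cN)$ of $\cG$ extending $(A,L)$ with the following properties:
\begin{enumerate}
\item[(a)] $P$ is Cohen--Macaulay;
\item[(b)] $i(\cG)$ is the locus where $P$ is smooth over $S$;
\item[(c)] $i^*\cN$ has a cubical structure;
\item[(d)] the translation action of $\cG$ on itself extends to $P$;
\item[(e)] $P$ is regular above each closed point of $S$ at which $A$ is tamely ramified.
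\end{enumerate}
\end{thm}

\begin{thm}\label{thm:normal}
Theorem~\ref{thm:main} remains true if (a) is replaced by the condition that $P$ is normal. In particular, Mumford's conjecture holds over every Dedekind scheme.
\end{thm}

Here $A$ is tamely ramified at a point if it acquires semiabelian reduction over a tamely ramified extension. This is automatic if the residue characteristic is zero or exceeds $2g+1$. At a point of semiabelian reduction one may ask, instead of (e), that $P$ be normal and Cohen--Macaulay with boundary of codimension at least two (Lemma~\ref{lemma:semiabelian}). In this way one recovers the existence theorems of \cite{MN} and \cite{N24}. The condition on the boundary can also be met for every elliptic curve (\S~\ref{subsec:elliptic}). In general it has to be given up.

\begin{thm}\label{thm:counter}
For every $g\geq2$ there is an abelian variety of dimension $g$ over $\bC((\pi))$ such that no integral proper $\bC[[\pi]]$-scheme contains its N\'eron model as an open subscheme with complement of codimension at least two.
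\end{thm}

Thus, among the conclusions of the main theorem of \cite{MN}, the bound on the codimension is the only one which fails for general N\'eron models. We do not know whether $P$ can be made normal and Cohen--Macaulay simultaneously above a wildly ramified point. For that problem without a group action, see \cite{MacB}.

The plan is as follows. In \S~\ref{sec:prelim} we reduce to a complete discrete valuation ring. In \S~\ref{sec:normal} we compactify $\cG$ by limits of translates of a divisor. This already proves Mumford's conjecture, and it uses neither semistable reduction nor resolution of singularities. In \S~\ref{sec:CM} we make Kawasaki's Macaulayfication equivariant when the closed fiber of $\cG$ contains no torus. In \S~\ref{sec:Mumford} we split off the toric part and restore it by a relative form of Mumford's construction. Theorems~\ref{thm:main} and \ref{thm:normal} are proved in \S~\ref{sec:proof}, and Theorem~\ref{thm:counter} in \S~\ref{sec:examples}.

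\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and convention}
We write $t_a$ for translation by $a$. The letter $R$ always denotes a complete discrete valuation ring (abbr.\ CDVR), with uniformizer $\pi$ and residue field $k$. If $S=\Spec R$, then $Z_0$ is the closed fiber of an $S$-scheme $Z$ and $Z^\wedge$ is its $\pi$-adic completion. We put $G:=\cG^0$ and $\Phi:=(\cG_0/G_0)(\bar k)$. An ideal is {\it vertical} if it contains a power of $\pi$.

A {\it test ring} over $R$ is the completed local ring $R'$ of a smooth $R$-scheme at a generic point of its closed fiber. Its fraction field is denoted by $K'$. The ring $R$ is itself a test ring. The homomorphism $R\to R'$ is regular, so base change to $R'$ preserves normality. N\'eron models commute with completion and with base change to test rings \cite[7.2]{BLR}. Hence $A(K')=\cG(R')$.

We often use the following consequence of flat descent. Let $Z'\to Z$ be a faithfully flat quasi-compact morphism of flat $S$-schemes. If a morphism from $Z_K$ to a separated $S$-scheme extends to $Z'$ after pullback, then it extends to $Z$. Indeed, the two pullbacks to $Z'\times_ZZ'$ agree on the generic fiber, which is schematically dense.

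\subsection{Good models}
In this subsection $S=\Spec R$.

\begin{defn}
A {\it model} of $A$ is a flat projective $S$-scheme $P$ with an identification $P_K=A$. For $H\in\{G,\cG\}$, it is {\it $H$-equivariant} if the addition of $A$ extends to $H\times_SP\to P$. The extension is then an action, and the orbit map of the unit section is a morphism $i:H\to P$. A model is {\it polarized by $L$} if a positive power of $L$ extends to an ample invertible sheaf on it. A model is {\it good} if it is $\cG$-equivariant and polarized by $L$, and $i:\cG\to P$ is an open immersion.

A closed subscheme of a $\cG$-equivariant model is {\it invariant} if its inverse images under the action and the projection coincide. A vertical ideal is {\it stable} if, after base change to any test ring $R'$, it is preserved by $A(K')$. The ideal of an invariant subscheme supported on $P_0$ is stable.
\end{defn}

\begin{lemma}\label{lemma:basic}
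Let $P$ be a model of $A$.
\begin{enumerate}
\item If $P$ is $\cG$-equivariant and smooth along the unit section, then $i$ is an isomorphism of $\cG$ onto the smooth locus of $P$.
\item Let $P'\to P$ be a morphism of $H$-equivariant models. If $H\to P$ is an open immersion, so is $H\to P'$.
\item If $t_a$ extends to $P_{R'}$ for every test ring $R'$ and every $a\in A(K')$, then $P$ is $\cG$-equivariant.
\item The blowing-up of a good model along a stable vertical ideal is good.
\item Let $R^*/R$ be a finite unramified Galois extension. A good model over $R^*$ to which the Galois action extends descends to a good model over $R$.
\item If $P$ is $\cG$-equivariant and polarized by $L\otimes[-1]^*L$, then it is polarized by $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The smooth locus is preserved by $\cG$, so $i$ factors through it. The N\'eron mapping property gives a morphism in the other direction. Both morphisms are the identity on $A$, so they are inverse to each other. Compare \cite[\S~3]{Kollar}.

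(2) The morphism $H\to P'\times_PH$ is a section of a separated morphism, hence a closed immersion. Its image is dense and its target is integral, so it is an isomorphism.

(3) Apply the hypothesis to the tautological points over the completed local rings of $\cG$ at the generic points of $\cG_0$. By descent and spreading out, the addition extends to $V\times_SP\to P$ for a fiberwise dense open $V\subset\cG$. The sum $V\times_SV\to\cG$ is smooth and surjective, and $(a,b,x)\mapsto a+(b+x)$ descends to $\cG\times_SP$.

(4) The blowing-up is polarized by $L$, because its exceptional divisor is vertical and relatively anti-ample. Now use (3) and (2).

(5) Galois descent is effective for projective schemes. The action and the open immersion descend, and the norm of an ample sheaf is ample.

(6) Put $L_+:=L\otimes[-1]^*L$ and $L_-:=L^2\otimes L_+^{-1}\in\Pic^0(A)$. The polarization defined by $L_+$ is an isogeny. Hence $L_-^n\simeq t_a^*L_+\otimes L_+^{-1}$ for some $n\geq1$ and $a\in A(K)$. If $\cN$ is ample and extends $L_+^m$, then $t_a^*\cN\otimes\cN^{n-1}$ is ample and extends $L^{2mn}$.
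\end{proof}

\subsection{Cubical structures and gluing}
Let $S$ again be a Dedekind scheme. By \cite[II, 1.1 and 1.2.1]{MB}, a positive power of $L$ extends to a cubical invertible sheaf $\cM$ on $\cG$. For a section $a$ of $\cG$ over a local $S$-scheme, the cubical structure gives
\begin{equation}\label{eq:square}
t_a^*\cM\otimes t_{-a}^*\cM\simeq\cM^2.
\end{equation}
Let $S^\circ\subset S$ be the open set of good reduction. Its complement is finite.

\begin{prop}\label{prop:glue}
For each $s\notin S^\circ$, let $P^s$ be a good model over the completion of $\cO_{S,s}$. Then there is a relative compactification $(P,i,\cN)$ satisfying (b)--(d) which induces each $P^s$ and equals $\cG$ over $S^\circ$. If $P^s$ is normal, Cohen--Macaulay or regular, then so is $P$ above $s$.
\end{prop}

\begin{proof}
Fix $s$ and let $R$ be the completed local ring. After passing to powers, we have an ample sheaf $\cN'$ on $P^s$ with $i^*\cN'\simeq\cM(V)$, where $V$ is a divisor supported on $\cG_0$. Choose a finite unramified extension $R^*/R$ and a set $Z\subset\cG(R^*)$ of representatives of $\Phi$. The divisor $\sum_{a\in Z}(t_a^*V+t_{-a}^*V)$ has the same multiplicity along all components of the closed fiber, so it is principal. By \eqref{eq:square}, the ample sheaf
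$$\bigotimes_{a\in Z}(t_a^*\cN'\otimes t_{-a}^*\cN')$$
restricts on $\cG_{R^*}$ to a power of $\cM$. Its norm $\cN^s$ is an ample sheaf on $P^s$ with the same property.

Passing to powers again, we may assume that every $\cN^s$ is very ample, that $\cM$ is relatively very ample over $S^\circ$, and that isomorphisms $i^*\cN^s\simeq\cM$ have been fixed. The direct image of $\cM$ over $S^\circ$ and the lattices $\Gamma(P^s,\cN^s)$ define a locally free sheaf $\cV$ on $S$ with generic fiber $\Gamma(A,\cM_K)$. Let $P$ be the closure of $A$ in $\bP(\cV)$ and $\cN:=\cO_P(1)$. Closure commutes with flat base change, so $(P,\cN)$ induces $(P^s,\cN^s)$, and it equals $(\cG,\cM)$ over $S^\circ$. The action, the open immersion, the isomorphism $i^*\cN\simeq\cM$ and the last assertion follow by faithfully flat descent. Property (b) follows from Lemma~\ref{lemma:basic}~(1).
\end{proof}

From now on $S=\Spec R$, unless stated otherwise.

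\section{Normal compactifications}\label{sec:normal}

\subsection{The model associated with a divisor}
Assume that $L$ is symmetric. Let $D\in|L^n|$ be an effective divisor with equation $s$, where $n\geq1$. By the theorem of the cube,
$$F(x,y):=s(x+y)s(x-y)$$
is a section of $L^{2n}\boxtimes L^{2n}$ on $A\times A$. This product is classical in the theory of theta functions; see \cite{Mum66}. Limits of translates of theta divisors also underlie the moduli spaces of \cite{Alexeev}. Here we take such limits on the non-proper scheme $G$.

Extend $L$ to an invertible sheaf $\cL$ on the regular scheme $G$, and put $V:=\Gamma(G,\cL^{2n})$. This is a $\pi$-adically separated $R$-submodule which spans $\Gamma(A,L^{2n})$. Since $R$ is complete, $V$ is free of finite rank. The map $V/\pi V\to\Gamma(G_0,\cL^{2n})$ is injective.

Let $\bP$ be the projective space of lines in $V$. The rule $x\mapsto[F(x,\cdot)]$ defines a morphism $A\to\bP_K$. It pulls $\cO(1)$ back to $L^{2n}$, so it is finite.

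\begin{defn}
Let $P_D$ be the normalization, in the function field of $A$, of the closure of the image of $A$ in $\bP$. Let $\varphi:P_D\to\bP$ be the natural morphism.
\end{defn}

Since $R$ is excellent, $\varphi$ is finite. Hence $P_D$ is a normal model polarized by $L$. The tautological section of $\cO(1)\boxtimes\cL^{2n}$ on $\bP\times_SG$ pulls back to an extension of $F$ to $P_D\times_SG$, again denoted by $F$. By the injectivity above, $F(x,\cdot)$ is nonzero for every geometric point $x$ of $P_D$.

Let $Q$ be an integral flat $S$-scheme of finite type and $x:Q\to P_D$ a morphism. Let $\cD_x\subset Q\times_SG$ be the closure of
$$\{(q,y)\in Q_K\times A;\ x(q)+y\in D\},$$
and put $\iota(q,y):=(q,-y)$.

\begin{lemma}\label{lemma:zero}
The zero set of $F(x(q),y)$ on $Q\times_SG$ is $\cD_x\cup\iota(\cD_x)$.
\end{lemma}

\begin{proof}
This is clear on the generic fiber. The scheme $Q\times_SG$ is integral, and the components of the zero set have codimension one. A component contained in the closed fiber would be a component of $Q_0\times G_0$. As $G_0$ is geometrically irreducible, it would contain a whole fiber $\{q\}\times G_0$. This is impossible.
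\end{proof}

\begin{prop}\label{prop:G-equiv}
The model $P_D$ is $G$-equivariant.
\end{prop}

\begin{proof}
Let $Q\subset G\times_SP_D\times_SP_D$ be the closure of the graph of the addition, with projections $a,x,x'$. The automorphism $(q,y)\mapsto(q,y+a(q))$ of $Q\times_SG$ carries $\cD_{x'}$ onto $\cD_x$, because it does so on the generic fiber.

Let $(a_0,x_0)$ be a geometric point of the closed fiber of $G\times_SP_D$, and $C$ the fiber of $Q$ over it. Let $Z$ be the zero set of $F(x_0,\cdot)$. By Lemma~\ref{lemma:zero}, applied to $x$ and to $x'$, the zero set of $F(x'(q),\cdot)$ is contained in
$$(Z-a_0)\cup(a_0-Z)$$
for every $q\in C$. This is a proper closed subset of the geometric fiber of $G$, and it does not depend on $q$. Choose a point $y$ outside it. Evaluation at $y$ is a linear form which vanishes nowhere on $\varphi(x'(C))$. Since $C$ is proper, $\varphi(x'(C))$ is finite, and hence so is $C$.

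Thus $Q\to G\times_SP_D$ is proper, birational and quasi-finite. Its target is normal, so it is an isomorphism.
\end{proof}

\begin{prop}\label{prop:open}
For a suitable $D$, the morphism $i:G\to P_D$ is an open immersion.
\end{prop}

\begin{proof}
Let $D_0\subset G_{\bar k}$ be the geometric closed fiber of the closure of $D$ in $G$. Let $H(D)\subset G(\bar k)$ be the closed subgroup of translations preserving each component of $D_0$. Choose $n$ and $D$ so that $H(D)$ is minimal.

We claim that $H(D)=0$. Suppose $0\neq h\in H(D)$. Since $G$ is quasi-projective \cite[6.4/1]{BLR}, there is an effective divisor on $G$ which contains $h$ but not the origin of $G_0$. It is the closure of its generic fiber, and that generic fiber is contained in some $D'\in|L^m|$. So $D'_0$ has a component containing $h$ but not $0$. Then $H(D+D')$ is a subgroup of $H(D)$ which does not contain $-h$, a contradiction.

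By Lemma~\ref{lemma:zero} with $Q=G$ and the flatness of the addition, the zero set of $F(i(x),\cdot)$ is $(D_0-x)\cup(x-D_0)$ for $x\in G(\bar k)$. Hence $i(x)$ determines the translates by $-x$ of the components of $D_0$ up to finitely many possibilities. These translates determine $x$, because $H(D)=0$. So $i$ is quasi-finite and birational, and Zariski's main theorem applies.
\end{proof}

\subsection{The component group}

\begin{thm}\label{thm:normal local}
Every polarized abelian variety over the fraction field of a CDVR has a normal good model.
\end{thm}

\begin{proof}
By Lemma~\ref{lemma:basic}~(6) we may assume that $L$ is symmetric. Choose a finite unramified Galois extension $R^*/R$ and a finite Galois stable set $Z=-Z\subset\cG(R^*)$ which contains $0$ and maps onto $\Phi$. Take $D$ over $K$ as in Proposition~\ref{prop:open}, and then work over $R^*$. Let $P$ be the normalization of the closure of the image of
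$$A\to\prod_{a\in Z}P_D,\qquad x\mapsto(x+a)_{a\in Z}.$$
The diagonal action of the smooth group scheme $G$ lifts to $P$, and so does the Galois action. Since $2\sum_{a\in Z}a=0$, the theorem of the square shows that $P$ is polarized by $L$.

For $a,b\in Z$ we have $a+b\in Z+G(R^*)$. Hence $x\mapsto x+a+b$ extends to $P\to P_D$, and therefore $t_b$ extends to $P$. The open sets $b+G$ cover $\cG$, so $P$ is $\cG$-equivariant. By Lemma~\ref{lemma:basic}~(2), $G\to P$ is an open immersion. By Lemma~\ref{lemma:basic}~(1) and (5), $P$ descends to a normal good model over $R$.
\end{proof}

\section{Cohen--Macaulay models in toric rank zero}\label{sec:CM}

In this section $k$ has characteristic $p>0$, the group $G_{\bar k}$ contains no nontrivial torus, and $P$ is a good model with ample sheaf $\cN$.

\subsection{Invariant hypersurfaces}

\begin{lemma}\label{lemma:hypersurface}
Let $Z\subset P$ be an invariant closed subscheme supported on $P_0$. Let $W\subset Z$ be a nowhere dense closed subset preserved by $\cG_0$. Then $Z$ has an invariant, locally principal, nowhere dense closed subscheme whose support contains $W$.
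\end{lemma}

\begin{proof}
Call such a subscheme a {\it solution}. We use the same word for other smooth groups acting on other schemes. There are two ways to transport solutions.

(i) A solution on $Z_\red$ gives one on $Z$. Indeed, the nilradical $I$ contains $p$, so $f\equiv f'\bmod I^j$ implies $f^p\equiv f'^p\bmod I^{j+1}$. Hence, for a large power $q$ of $p$, the $q$-th power of a lift of a local function on $Z_\red$ is independent of the lift. The same holds on $\cG\times_SZ$. So the $q$-th powers of lifts of local equations generate an invariant ideal.

(ii) Let $\rho:Z'\to Z$ be equivariant, finite locally free and surjective. The norm of a solution for $(Z',\rho^{-1}W)$ is a solution for $(Z,W)$. Indeed, the norm commutes with base change, and its support is the image of the support.

By (i), and by (ii) for finite extensions of $k$, we may work over $\bar k$ and assume $Z$ reduced. It suffices to find a solution for the connected group $G_{\bar k}$, since we can then add its translates under $\Phi$.

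By Chevalley's theorem, $G_{\bar k}$ is an extension of an abelian variety by a smooth connected unipotent group $U$. A power $q$ of $p$ kills $U$. Then $B:=qG_{\bar k}$ is an abelian variety, and $B\times U\to G_{\bar k}$ is an isogeny. So it suffices to find a solution for $B\times U$.

We first remove $B$, by an argument of Nishi--Matsumura type (compare \cite{Brion}). The pullback of $\cN$ under the action of $B$ defines a $B$-equivariant morphism $\psi:P_{\bar k}\to\Pic_B$. The scheme $P_{\bar k}$ is connected and $\psi(0)=\cN_{|B}$ is ample. Hence $\psi$ maps into a component $\Pi$ of $\Pic_B$ for which the orbit map $B\to\Pi$ of $\psi(0)$ is finite, flat and surjective. As a variety $U$ is an affine space, so it has no nonconstant morphism to $\Pi$. Hence $\psi_{|Z}$ is $U$-invariant. Put $F:=Z\cap\psi^{-1}(\psi(0))$. The action map $B\times F\to Z$ is a base change of $B\to\Pi$, and it is $B\times U$-equivariant. By (ii), it suffices to find a solution for $U$ acting on $(F,W\cap F)$. By (i), we may also assume that $F$ is reduced and connected.

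Consider the morphism $U\to\Pic_F$ given by $u\mapsto u^*\cN\otimes\cN^{-1}$. An affine space has no nonconstant morphism to an abelian variety or a torus. So the image lies in the unipotent part of $(\Pic^0_F)_\red$, which is killed by a power of $p$. After replacing $\cN$ by a power, its two pullbacks to $U\times F$ are therefore isomorphic. Normalize the isomorphism along $0\times F$. It is then a $U$-linearization, because every unit on $U\times U\times F$ is constant.

Let $F_j$ be the irreducible components of $F$. For $m$ large, the sections of $\cN^m$ on $F$ which vanish on $W\cap F$ and on all $F_l$ with $l\neq j$ form a nonzero $U$-module. Since $U$ is unipotent, this module contains an invariant section $f_j\neq0$. The zero scheme of $\sum_jf_j$ is a solution.
\end{proof}

\subsection{Macaulayfication}
For a noetherian local ring $(O,\fm)$ put
$$\fa(O):=\prod_{j<\dim O}\Ann H^j_\fm(O).$$

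\begin{thm}[{Kawasaki \cite[\S~4]{Kawasaki}; see also \cite[\S~3]{Ces}}]\label{thm:Kawasaki}
Let $O$ be a local domain which is a quotient of a regular local ring. Let $r_1,\dots,r_s$ be part of a system of parameters, and put $O_j:=O/(r_1,\dots,r_j)$. Suppose that the image of $r_j$ lies in $\fa(O_{j-1})$ for $1\leq j\leq s$, and that $O_s$ is Cohen--Macaulay. Then the blowing-up of $\Spec O$ along $\prod_{j=1}^s(r_1,\dots,r_j)$ is Cohen--Macaulay.
\end{thm}

As in \cite{Ces}, we take a thickening of the closed fiber as the first hypersurface.

\begin{prop}\label{prop:CM0}
The blowing-up of $P$ along a suitable invariant vertical ideal is a Cohen--Macaulay good model.
\end{prop}

\begin{proof}
Embed $P$ in $\bP^N_R$. For a closed subscheme $Z\subset P$ of pure codimension $c$ in $\bP^N_R$, put
$$\fa_Z:=\prod_{j>c}\Ann_{\cO_Z}\mathcal{E}xt^j(\cO_Z,\cO_{\bP^N_R}).$$
By local duality, its stalk at a closed point $x$ is $\fa(\cO_{Z,x})$. Its zero set is the non-Cohen--Macaulay locus of $Z$, which is nowhere dense. If $Z$ is invariant, this locus is preserved by $\cG$, because the action and the projection $\cG\times_SZ\to Z$ are smooth.

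Since $A$ is smooth, $\fa_P$ contains $\pi^m$ for some $m\geq1$. Let $Z_1\subset P$ be defined by $\pi^m$. Given $Z_j$, apply Lemma~\ref{lemma:hypersurface} to its non-Cohen--Macaulay locus, and raise the resulting ideal to a power contained in $\fa_{Z_j}$. This defines $Z_{j+1}\subset Z_j$. Each $Z_j$ is invariant, and it is empty or of pure dimension $g+1-j$. In particular $Z_{g+2}=\emptyset$.

Let $\cI\subset\cO_P$ be the product of the ideals of $Z_1,\dots,Z_{g+1}$. Let $x$ be a closed point of $P$, and $s$ the largest index with $x\in Z_s$. Then $Z_s$ is Cohen--Macaulay at $x$, and local equations of $Z_1,\dots,Z_s$ satisfy the hypotheses of Theorem~\ref{thm:Kawasaki}. Hence the blowing-up along $\cI$ is Cohen--Macaulay. It is good by Lemma~\ref{lemma:basic}~(4).
\end{proof}

\section{Relative Mumford families}\label{sec:Mumford}

Lemma~\ref{lemma:hypersurface} fails in the presence of a torus, already for the node of a nodal cubic. We therefore treat the toric part separately. In this section $k$ is arbitrary.

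\subsection{Partial uniformization}
We recall Raynaud's uniformization from \cite[\S\S~1--2]{BL} and \cite[\S~1]{BX}. There is an extension $E$ of an abelian variety $B$ by a torus $T_E$, and an \'etale lattice $M\subset E$, all defined over $K$, such that $A^\an=E^\an/M$. Over a finite Galois extension of $K$, the variety $B$ has good reduction, $T_E$ and $M$ are split, and the following hold.
\begin{enumerate}
\item[(U1)] The valuation map of $T_E$ extends to a Galois equivariant continuous homomorphism $\val:E^\an\to X_*(T_E)_\bR$. It maps $M$ isomorphically onto a full lattice in $X_*(T_E)_\bQ$.
\item[(U2)] The pullback of $L$ to $E^\an$ is the pullback of an invertible sheaf $L_B$ on $B$. In particular it is $T_E$-linearized. The action of $m\in M$ on its sections adds $\lambda(m)$ to the weight, for a homomorphism $\lambda:M\to X^*(T_E)$.
\item[(U3)] For any data of this kind, the induced sheaf on $E^\an/M$ is ample iff $L_B$ is ample and the symmetric form $b$ defined by $b(\val m,\cdot)=\lambda(m)$ is positive definite.
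\end{enumerate}
If $A$ has semiabelian reduction, then $T_E$ and $M$ are unramified and $B$ has good reduction over $K$.

\begin{prop}\label{prop:partial}
After replacing $L$ by a power, there exist over $K$ a polarized abelian variety $(A_1,L_1)$, an extension
$$0\to T\to\tG\xrightarrow{q}A_1\to0$$
by an unramified torus $T$ with character group $X$, and an unramified lattice $Y\subset\tG$, with the following properties.
\begin{enumerate}
\item The geometric closed fiber of the N\'eron model $\cG_1$ of $A_1$ contains no nontrivial torus.
\item $A^\an=\tG^\an/Y$, and $L$ pulls back to $q^*L_1$.
\item The valuation map of $T$ extends to a continuous homomorphism $\nu:\tG^\an\to X^\vee_\bR$, which maps $Y$ isomorphically onto a full lattice.
\item The action $S_y$ of $y\in Y$ on sections of $q^*L_1$ adds $b(\nu(y),\cdot)\in X$ to the weight, where $b$ is a Galois invariant positive definite form on $X^\vee_\bQ$.
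\end{enumerate}
\end{prop}

\begin{proof}
Tensoring the Galois conjugates of the linearization in (U2), we may assume that it is defined over $K$. Then $b$ is Galois invariant. Write $X_*(T_E)_\bQ=N\oplus N'$, where the inertia group acts trivially on $N$ and has no invariants in $N'$. The two summands are orthogonal for $b$.

Let $T\subset T_E$ be the subtorus corresponding to $N$, and put
$$M':=M\cap\val^{-1}(N'),\quad Y:=M/M',\quad \tG:=E^\an/M',\quad A_1:=(E/T)^\an/M'.$$
Let $\nu$ be the $N$-component of $\val$. It embeds $Y$ in $N$, so $Y$ is unramified. By orthogonality, the characters in $\lambda(M')$ are trivial on $T$. Hence the actions of $T$ and $M'$ on the pullback of $L$ commute, and this sheaf descends to a sheaf $L_1$ on $A_1$. The form attached to $L_1$ is $b_{|N'}$, so $L_1$ is ample by (U3). By rigid GAGA, $A_1$, $L_1$ and the extension $\tG$ are algebraic. They descend to $K$, since the construction is Galois equivariant. This gives (2)--(4), with the form $b_{|N}$.

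For (1), consider the base change homomorphism from $\cG_1$ to the N\'eron model of $A_1$ over the above Galois extension. On geometric closed fibers it is injective on torsion points of order invertible in $k$, and its image is fixed by inertia. The toric part of the target has rational cocharacter space $N'$, which has no inertia invariants. This proves (1).
\end{proof}

For the rest of this section we assume that $T$ and $Y$ are split. We fix a normal good model $P_1$ of $(A_1,L_1)$. After replacing $L$ by a power, $L_1$ extends to an ample sheaf $\cN_1$ on $P_1$.

\subsection{The sheaves $\cF(\chi,r)$}
Write $q_*\cO_\tG=\bigoplus_{\chi\in X}\cO_\chi$, where $\cO_\chi\in\Pic^0(A_1)$ is the sheaf of functions of weight $\chi$. We use the following form of Zariski's lemma, which holds also over test rings.
\begin{enumerate}
\item[(Z)] Two invertible extensions to $P_1$ of the same sheaf on $A_1$ which are numerically equivalent on the closed fiber differ by a power of $\pi$.
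\end{enumerate}
Indeed, the closed fiber is connected, so a numerically trivial vertical divisor is a rational multiple of it. The multiple is an integer, because some component has multiplicity one.

There is $n\geq1$ such that, for $\chi\in nX$, the sheaf $\cO_\chi$ has an invertible extension $\cF_\chi$ to $P_1$ which is numerically trivial on the closed fiber. To see this, note that for $n$ sufficiently divisible we have $\cO_\chi\simeq t_a^*L_1\otimes L_1^{-1}$ with $a\in\cG_1^0(R)$, and take $t_a^*\cN_1\otimes\cN_1^{-1}$. We fix any $n$ for which the $\cF_\chi$ exist, and put
$$\Lambda:=\Hom(nX,\bZ)\subset X^\vee_\bQ.$$
We normalize $\cF_\chi$ so that a generator along the unit section takes a unit value at the origin of $\tG$. By (Z) it is then unique, and $\cF_\chi\cF_{\chi'}=\cF_{\chi+\chi'}$.

\begin{lemma}\label{lemma:translate}
Let $R'$ be a test ring and $z\in\tG(K')$. Then $\nu(z)\in\Lambda$, and $t_z^*\cF_\chi=\pi^{\langle\chi,\nu(z)\rangle}\cF_\chi$ over $R'$ for every $\chi\in nX$.
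\end{lemma}

\begin{proof}
The point $q(z)$ acts on $P_{1,R'}$. By (Z), the formula holds with some homomorphism $\nu':\tG(K')\to\Lambda$ in place of $\nu$. Restriction to the unit section shows that $\langle\chi,\nu'(z)\rangle$ is the valuation at $z$ of a generator of $\cF_\chi$ along the section $q(z)$. This description extends $\nu'$ to a continuous function on $\tG^\an$, and $\nu'-\nu$ is $T$-invariant. Since $A_1^\an$ is compact, $\nu'-\nu$ is bounded. A bounded homomorphism to $X_\bR^\vee$ is zero.
\end{proof}

For $\chi\in X$ and $r\in\frac1n\bZ$, let $\cF(\chi,r)$ be the sheaf on $P_1$ of rational sections $f$ of $\cO_\chi$ with $f^n\in\pi^{nr}\cF_{n\chi}$. Since $P_1$ is normal, this condition consists of lower bounds for the orders of $f$ along prime divisors. So $\cF(\chi,r)$ is a coherent extension of $\cO_\chi$, and its formation commutes with base change to test rings. We have:
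\begin{enumerate}
\item[(F1)] $\cF(\chi,r)$ decreases as $r$ grows, and $\cF(\chi,r)\cF(\chi',r')\subset\cF(\chi+\chi',r+r')$;
\item[(F2)] if $(\chi',r')\in nX\times\bZ$, then $\cF(\chi',r')=\pi^{r'}\cF_{\chi'}$ and the inclusion in (F1) is an equality;
\item[(F3)] $t_z^*\cF(\chi,r)=\cF(\chi,r+\langle\chi,\nu(z)\rangle)$ for $z\in\tG(K')$.
\end{enumerate}

\subsection{The model associated with $P_1$}
Let $\Del$ be the Delaunay decomposition of $X_\bR^\vee$ defined by the lattice $\Lambda$ and the form $b$. Its cells are bounded polytopes with vertices in $\Lambda$, and it is invariant under translation by $\Lambda$. For $\Delta\in\Del$ put $h_\Delta(\chi):=-\min_\Delta\chi$ and
$$\cB_\Delta:=\bigoplus_{\chi\in nX}\pi^{h_\Delta(\chi)}\cF_\chi\ \subset\ \cA_\Delta:=\bigoplus_{\chi\in X}\cF(\chi,h_\Delta(\chi)).$$
The relative spectra of the $\cB_\Delta$ glue to a $P_1$-scheme $\tQ$. Locally on $P_1$, it is the product of $P_1$ and the $S$-torus embedding defined by $\Del$ and $\Lambda$. Its generic fiber is $\tG/T[n]$.

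By the definition of $\cF(\chi,r)$, the algebra $\cA_\Delta$ is the integral closure of $\cB_\Delta$ in $q_*\cO_\tG$. So the relative spectra of the $\cA_\Delta$ glue to the normalization $\tP$ of $\tQ$ in $\tG$, which is finite over $\tQ$. Since $P_1$ is proper and the cells cover $X_\bR^\vee$, the generic fiber of $\tP^\wedge$ is $\tG^\an$. By (F3), every $z\in\tG(K')$ acts on $\tP_{R'}$, carrying the chart of $\Delta$ to the chart of $\Delta+\nu(z)$.

\begin{prop}\label{prop:Mumford}
There is a good model $P$ of $A$ with $P^\wedge=\tP^\wedge/Y$. The morphism $\tP^\wedge\to P^\wedge$ is \'etale.
\end{prop}

\begin{proof}
{\it Step 1.} We construct an invertible sheaf on $\tP$. Put $Y':=mY$ with $m$ sufficiently divisible. For $y\in Y'$ and $w:=\nu(y)$ we then have $q(y)\in\cG_1^0(R)$ and $b(w,\cdot)\in nX$. The action $S_y$ is an isomorphism $t_{q(y)}^*L_1\to L_1\otimes\cO_{b(w,\cdot)}$. By (Z), there is an integer $\alpha(w)$ with
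$$S_y(\cN_1)=\pi^{\alpha(w)}\cF_{b(w,\cdot)}\cN_1.$$
Lemma~\ref{lemma:translate} gives $\alpha(w+w')=\alpha(w)+\alpha(w')+b(w,w')$. So $\alpha$ extends to a rational polynomial on $X_\bR^\vee$ with quadratic part $b(w,w)/2$.

For an affine function $l=\chi+r$ with $(\chi,r)\in nX\times\bZ$, put $\cN_1(l):=\pi^r\cF_\chi\cN_1$. Then
\begin{equation}\label{eq:Sy}
S_y(\cN_1(l))=\cN_1(l'),\quad\text{where}\quad(l'+\alpha)(u)=(l+\alpha)(u+w).
\end{equation}
Let $\psi$ be the function which is affine on each cell and equals $\alpha$ on $\Lambda$. It is convex, its domains of linearity are the maximal cells, and $\psi-\alpha$ is $\Lambda$-periodic. Replacing $L$, $L_1$ and $\cN_1$ by a power multiplies $\psi$ by an integer. So we may assume that, for each maximal cell $\Delta$, the affine function $l_\Delta$ equal to $-\psi$ on $\Delta$ lies in $nX\times\bZ$.

The modules $\cN_1(l_\Delta)\cB_\Delta$ glue to an invertible sheaf on $\tQ$. Its pullback $\tilde\cN$ to $\tP$ extends $q^*L_1$, and it is preserved by $Y'$ because of \eqref{eq:Sy}.

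The closed fiber of $\tQ$ is the union of bundles $\tQ_v$ of complete toric varieties over $P_{1,0}$, indexed by $v\in\Lambda$. By the strict convexity of $\psi$, our sheaf on $\tQ_v$ is the pullback of $\cO(1)$ under a finite morphism
$$\tQ_v\to\bP\Bigl(\bigoplus_{\Delta\ni v}\cN_1(l_\Delta)\Bigr),$$
where $\Delta$ runs over maximal cells. Each $\cN_1(l_\Delta)$ is numerically equivalent to $\cN_1$, hence ample. So $\tilde\cN$ is ample on every component of $\tP_0$.

{\it Step 2.} We take the quotient as in \cite[\S~3]{Mum72} and \cite[III, \S~4]{FC}. For $m$ large, the formal scheme $\tP^\wedge/Y'$ is obtained by gluing charts. It is proper, and $\tilde\cN$ descends to an ample sheaf on it. Hence it is the completion of a flat projective $S$-scheme. The finite group $Y/Y'$ acts freely on this scheme, since no nonzero translation preserves a cell. Let $P$ be the quotient. Its generic fiber is $A$ by GAGA, and the norm of the ample sheaf extends a power of $L$.

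{\it Step 3.} Let $R'$ be a test ring. Since $H^1(K',Y)=0$, every $a\in A(K')$ lifts to $\tG(K')$. The lift acts on $\tP_{R'}$ and commutes with $Y$. Hence $t_a$ extends to $P_{R'}^\wedge$, and by formal GAGA to $P_{R'}$. By Lemma~\ref{lemma:basic}~(3), $P$ is $\cG$-equivariant.

The scheme $\cG_1^0$ is regular with integral closed fiber. So on $\cG_1^0$ each $\cO_\chi$ has a unique invertible extension normalized along the unit section. These extensions are multiplicative in $\chi$, and they equal $\cF(\chi,0)$. Hence over $\cG_1^0$ the chart of the cell $\{0\}$ is a torsor under a torus, and it contains the unit section. By Lemma~\ref{lemma:basic}~(1), $P$ is good.
\end{proof}

\subsection{Change of $P_1$}

\begin{lemma}\label{lemma:CM fibers}
Let $P_1'\to P_1$ be a morphism of models such that every $\cF(\chi,r)$ generates an invertible sheaf $\cF'(\chi,r)$ on $P_1'$. Let $\tP'$ be the closure of $\tG$ in $\tP\times_{P_1}P_1'$. Then $\tP'\to P_1'$ is flat with Cohen--Macaulay fibers.
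\end{lemma}

\begin{proof}
Fix a maximal cell $\Delta$ and put $h:=h_\Delta$. The corresponding chart of $\tP'$ has algebra $\bigoplus_\chi\cF'(\chi,h(\chi))$, which is flat. Its fibers over $A_1$ are smooth. Let $C$ be its fiber at a point of $P'_{1,0}$ with residue field $\kappa$.

Near this point choose generators $e(\chi,r)$ of the $\cF'(\chi,r)$ such that
$$e(\chi',r')e(\chi,r)=e(\chi+\chi',r+r')\qquad((\chi',r')\in nX\times\bZ).$$
This is possible by (F2). The images $e_\chi$ of the $e(\chi,h(\chi))$ form a basis of $C$. Fix a rational interior point $c$ of $\Delta$, and put $\deg e_\chi:=h(\chi)+\langle\chi,c\rangle$. This function is subadditive, and positive for $\chi\neq0$. The $e_\chi$ with $\chi\in nX$ span a subring $C'$, which is graded because $\pi=0$ in $\kappa$. Filter the $C'$-module $C$ increasingly by degree.

The associated graded module is the $C'$-module underlying the ring $\bar C$ which has basis $(e_\chi)_{\chi\in X}$ and multiplication
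$$e_\chi e_{\chi'}=\begin{cases}e_{\chi+\chi'}&\text{if }h(\chi+\chi')=h(\chi)+h(\chi'),\\0&\text{otherwise.}\end{cases}$$
This ring is the quotient, by the monomial $(0,1/n)$, of the $\kappa$-algebra of the normal semigroup
$$\{(\chi,r)\in X\times\tfrac1n\bZ;\ r\geq h(\chi)\}.$$
So $\bar C$ is Cohen--Macaulay by \cite{Hochster}. It is finite over $C'$, since $e_\chi^n=e_{n\chi}$. Hence it is free over a graded Noether normalization $\kappa[\theta_1,\dots,\theta_d]\subset C'$. A homogeneous basis of $\bar C$ lifts to a basis of $C$. Thus $C$ is finite and free over a polynomial ring, and therefore Cohen--Macaulay.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:normal}}\label{sec:proof}

\subsection{The tame case}

\begin{lemma}\label{lemma:semiabelian}
Suppose that $A$ has semiabelian reduction. Then $A$ has a good model $P$ which is \'etale locally an $S$-torus embedding with reduced closed fiber. In particular, $P$ is normal and Cohen--Macaulay, and $\cG_0$ is dense in $P_0$. If $(A,L)$ is obtained by base change along a finite Galois extension of complete discretely valued fields, then the Galois action extends to $P$.
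\end{lemma}

\begin{proof}
Here $\tG=E$ and $A_1=B$. Over an unramified splitting extension, apply Proposition~\ref{prop:Mumford} with $P_1$ the abelian scheme $\cG_1$ and $n=1$. Then $\tP=\tQ$, whose local structure is as stated. By Artin approximation, $P$ has the same \'etale local structure. The scheme $\tP$ and the action of $Y$ depend only on $(E,M,b)$. So all Galois actions in question extend, and we conclude by Lemma~\ref{lemma:basic}~(5).
\end{proof}

We use Gabber's modification theorem in its functorial form \cite[VIII, 1.1 and 5.6.1; VI, 3.2]{ILO}. Let $Z$ be a log regular projective $R$-scheme, and $U$ the locus where its log structure is trivial. Let a finite group $\Gamma$ act tamely on $Z$ and freely on $U$. Then there is a $\Gamma$-equivariant composite $Z'\to Z$ of normalized blowings-up with centers outside $U$ such that $Z'/\Gamma$ is log regular, with trivial locus $U/\Gamma$. Its formation commutes with strict, equivariant, regular morphisms which preserve inertia groups. Likewise, a log regular scheme has a projective resolution which does not change the trivial locus and commutes with strict regular morphisms \cite[VIII, \S~3.4]{ILO}. For log smooth models of tamely ramified abelian varieties, see also \cite{BS}.

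\begin{prop}\label{prop:tame}
If $A$ is tamely ramified, then it has a regular good model.
\end{prop}

\begin{proof}
Choose a tame Galois extension of $K$, with group $\Gamma$, over which $A$ has semiabelian reduction. Let $Z$ be the model of Lemma~\ref{lemma:semiabelian} over this extension, regarded as an $R$-scheme. It is log regular for the log structure defined by its closed fiber. The group $\Gamma$ acts tamely on $Z$ and freely on $Z_K$.

Through the base change homomorphism of N\'eron models, $\cG$ acts on $Z$ and commutes with $\Gamma$. The projection $\cG\times_SZ\to Z$ is smooth, strict and $\Gamma$-equivariant, and it preserves inertia groups. The same holds for the action, which differs from the projection by a $\Gamma$-equivariant automorphism. By functoriality the action lifts to $Z'$. It descends to $Z'/\Gamma$ because $\cG$ is flat, and it lifts to the resolution $P$ of $Z'/\Gamma$.

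All centers lie in the closed fiber, so $P$ is a regular $\cG$-equivariant model of $A$. Taking norms along $Z'\to Z'/\Gamma$, we see that it is polarized by $L$. Sections of a regular model lie in its smooth locus \cite[3.1/2]{BLR}. So $P$ is good by Lemma~\ref{lemma:basic}~(1).
\end{proof}

If $k$ has characteristic zero, one may instead apply functorial resolution \cite{Temkin} to the model of Theorem~\ref{thm:normal local}.

\subsection{The wild case}

\begin{prop}\label{prop:wild}
If $k$ has positive characteristic, then $A$ has a Cohen--Macaulay good model.
\end{prop}

\begin{proof}
Take the data of Proposition~\ref{prop:partial}, and a normal good model $P_1$ of $(A_1,L_1)$ over $R$ (Theorem~\ref{thm:normal local}). Let $R^*/R$ be a finite unramified Galois extension splitting $T$ and $Y$, with group $\Gamma$. Apply \S~\ref{sec:Mumford} to $P_{1,R^*}$. The group $\Gamma$ permutes the sheaves $\cF(\chi,r)$ and preserves $\Del$. So it acts on $\tP$ and on the good model $P$ over $R^*$.

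By (F1) and (F2), $\pi^{-nr}\cF_{-n\chi}\cF(\chi,r)^n$ is a vertical ideal, which depends only on the class of $(\chi,r)$ modulo $nX\times\bZ$. Let $\cJ$ be the product of these ideals over the finitely many classes. It is preserved by $\Gamma$. It is stable by (F3), since $\tG(K')\to A_1(K')$ is surjective for every test ring over $R^*$. By Lemma~\ref{lemma:basic}~(4) and (5), its blowing-up descends to a good model of $A_1$ over $R$.

Apply Proposition~\ref{prop:CM0} to that model. We obtain a Cohen--Macaulay model $f:P_1'\to P_1$. Over $R^*$, the ideal $\cJ$ becomes invertible on $P_1'$, and hence so does each of its fractional factors $\cF(\chi,r)$.

A suitable positive combination $V$ of the exceptional divisors of the two blowings-up is $f$-anti-ample. Since $P_1$ is normal, $\cI:=f_*\cO(-mV)$ is a vertical ideal of $\cO_{P_1}$. For $m$ large, $f$ is the blowing-up along $\cI$. Over $R^*$ the ideal $\cI$ is stable and preserved by $\Gamma$, because the same is true of $V$.

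Hence $\cI\cO_\tP$ is preserved by $Y$, by $\Gamma$ and by every $\tG(K')$. It descends to a stable vertical ideal on $P$ preserved by $\Gamma$. The blowing-up $P'$ along this ideal is good, and it descends to $R$. The completion of $P'$ is the \'etale quotient by $Y$ of the completion of the blowing-up of $\tP$ along $\cI\cO_\tP$. That blowing-up is the scheme $\tP'$ of Lemma~\ref{lemma:CM fibers}, so it is Cohen--Macaulay. Therefore $P'$ is Cohen--Macaulay.
\end{proof}

\subsection{Completion of the proofs}
Let $S$ be a Dedekind scheme. At the tamely ramified points of bad reduction take the models of Proposition~\ref{prop:tame}. At the other points of bad reduction the residue characteristic is positive. There, take the models of Proposition~\ref{prop:wild} for Theorem~\ref{thm:main}, and those of Theorem~\ref{thm:normal local} for Theorem~\ref{thm:normal}. Both theorems now follow from Proposition~\ref{prop:glue}.\qed

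\section{Examples}\label{sec:examples}

\subsection{Elliptic curves}\label{subsec:elliptic}
Let $g=1$, and in \S~\ref{sec:normal} take $D$ to be the origin and $L=\cO(D)$. Then $H(D)=0$, and $\varphi:P_D\to\bP^1_R$ has degree two. The section $F(x,0)=s(x)^2$ has a double zero on $G_0$, so $\varphi$ already has degree two on $G_0$. Hence $G_0$ is dense in the closed fiber of $P_D$.

In the proof of Theorem~\ref{thm:normal local}, no component of $P_0$ is contracted by all the projections to $P_D$. So $\cG_0$ is dense in $P_0$. The normal surface $P$ is Cohen--Macaulay, and by Lemma~\ref{lemma:basic}~(6) it is polarized by every ample sheaf on $A$. Thus (a)--(d) hold with a boundary of codimension at least two, for every reduction type.

\subsection{A surface with an irrational threshold}
We turn to Theorem~\ref{thm:counter}. The obstruction is an irrational threshold, as in Cutkosky's work on Zariski decompositions \cite{Cutkosky}. We control curves on an abelian surface through a quotient of Kummer type, as is done for Seshadri constants in \cite{Bauer}.

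Let $\zeta\in\bC$ be a primitive sixth root of unity. Put $\beta:=60+\zeta$ and $\ell:=|\beta|^2=3661$. Let $B$ be the quotient of $\bC^2$ by the image of
$$\bZ[\zeta]^2\ni(z_1,z_2)\mapsto\bigl(z_1+\sqrt2\beta z_2,\ \overline{z_1-\sqrt2\beta z_2}\bigr).$$
Multiplication by $\zeta$ on $\bZ[\zeta]^2$ induces an automorphism $\sigma$ of $B$ with tangent eigenvalues $\zeta$ and $\zeta^5$. Since $1-\zeta$ is a unit, its only fixed point is $0$.

The $\sigma$-invariant classes in $H^2(B,\bZ)$ are the forms $\frac2{\sqrt3}\op{Im}H$, where $H$ is a hermitian $2\times2$ matrix over $\bZ[\zeta]$. Such a class has square $-2\det H$; the sign comes from conjugating one coordinate. It has type $(1,1)$ iff $H$ is a real combination of the two forms $|z_1\pm\sqrt2\beta z_2|^2$, that is, iff
$$H=2m_1\op{Re}(\bar z_1\beta z_2)+m_2(|z_1|^2+2\ell|z_2|^2)\qquad(m_1,m_2\in\bZ).$$
Hence $\NS(B)^\sigma=\bZ^2$, with quadratic form $2\ell(m_1^2-2m_2^2)$. In particular $B$ is projective.

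Choose local parameters $x,y$ at $0$ with $\sigma^*x=\zeta x$ and $\sigma^*y=\zeta^5y$. Let $X$ be the blowing-up of $B$ along $(x^5,y)$, and $E$ its exceptional curve. The surface $X$ is normal, with a single singular point of type $A_4$. We have
$$\op{ord}_Ex=1,\quad\op{ord}_Ey=5,\quad E^2=-1/5,\quad K_X=5E.$$
We identify classes on $B$ with their pullbacks to $X$.

\begin{lemma}\label{lemma:threshold}
There exist an ample class $L_0\in\NS(B)^\sigma$, an irrational number $\mu$, a rational number $0\leq\epsilon<\mu$ and a $\bQ$-divisor $E'\geq E$ on $X$ such that
\begin{enumerate}
\item $L_0-\lambda E$ is not pseudoeffective for $\lambda>\mu$;
\item $L_0-\epsilon E-(\lambda-\epsilon)E'$ is nef for $\epsilon\leq\lambda\leq\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By an {\it orbit} we mean the reduced sum of the $\sigma$-translates of an irreducible curve on $X$. We use the Zariski decomposition on normal surfaces \cite{Sakai}.

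{\it Step 1. Every orbit $C$ satisfies $C^2\geq-12$.} We may assume $C\neq E$. In codimension one, the map $X\to X/\sigma$ is ramified only along $E$, with index $6$. So $K_{X/\sigma}$ is numerically trivial. On the minimal resolution of $X/\sigma$, the anticanonical class is therefore effective and exceptional. By adjunction, the strict transform of the image $\bar C$ of $C$ has square at least $-2$. Hence $C^2=6\bar C^2\geq-12$.

{\it Step 2. The negative part of a $\sigma$-invariant pseudoeffective class is a multiple of a single orbit.} By uniqueness it is a combination of orbits. Suppose that two distinct orbits $C,C'$ occur. Their classes are $M-mE$ and $M'-m'E$, with $M,M'\in\NS(B)^\sigma$ and $m,m'\in\bZ$. We have $5\,C\cdot C'\equiv-mm'\bmod\ell$, and similarly for $C^2$ and $C'^2$. So the integer
$$25\bigl(C^2C'^2-(C\cdot C')^2\bigr)$$
is divisible by $\ell$. It is positive by negative definiteness, and at most $25\cdot144=3600$ by Step~1. This is a contradiction.

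{\it Step 3. Choice of $L_0$.} For an ample class $M\in\NS(B)^\sigma_\bR$, let $\mu(M)$ be the largest $\lambda$ such that $M-\lambda E$ is pseudoeffective. This function is concave, hence continuous.

Suppose that $M$ and $\mu(M)$ are rational. The class $M-\mu(M)E$ is not big, so its positive part is a rational invariant class of square zero. But the equation
$$10\ell(m_1^2-2m_2^2)=m^2$$
has no nonzero rational solution, because its left side has odd $5$-adic valuation unless $m_1=m_2=0$. So the positive part is zero, and $M-\mu(M)E$ is a positive multiple of an orbit $C$ with $C^2<0$.

For $M'$ close to $M$, the class $M'-\mu(M')E$ is negative on $C$, so its negative part is a multiple of $C$. If $M'$ and $\mu(M')$ are rational, it follows as above that $M'$ is proportional to $M$. Since $\NS(B)^\sigma$ has rank two, there is an ample $L_0\in\NS(B)^\sigma$ for which $\mu:=\mu(L_0)$ is irrational.

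{\it Step 4.} If $L_0-\mu E$ is nef, take $\epsilon=0$ and $E'=E$. Otherwise let $\epsilon<\mu$ be the largest number such that $L_0-\epsilon E$ is nef. For $\epsilon<\lambda\leq\mu$, the negative part of $L_0-\lambda E$ is a positive multiple of an orbit $C$ with $(L_0-\lambda E)\cdot C<0$. This forces $E\cdot C>0$. So $C$ is also negative on $L_0-\mu E$, and by Step~2 it is independent of $\lambda$. It follows that $\epsilon=(L_0\cdot C)/(E\cdot C)$, which is rational. Put
$$E':=E+\frac{E\cdot C}{|C^2|}\,C.$$
Then the class in (2) is the positive part of $L_0-\lambda E$.
\end{proof}

\subsection{A twisted deformation}
We deform $B$ so that only the multiples of $L_0$ survive in $\NS(B)^\sigma$, and then twist by $\sigma$. Twists of constant families appear in the examples of \cite[\S~3]{Kollar}.

The $2$-form of $B$ is $\sigma$-invariant. So the cup product
$$H^1(B,T_B)^\sigma\times H^1(B,\Omega_B^1)^\sigma\to H^2(B,\cO_B)$$
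is a perfect pairing, and its second factor is $\NS(B)^\sigma\otimes\bC$. Choose $\kappa\in H^1(B,T_B)^\sigma$ whose annihilator is $\bC L_0$. The local moduli space of the polarized abelian surface $(B,L_0)$ is formally smooth, and so is its $\sigma$-fixed locus. Hence there is a projective abelian scheme over $\bC[[\tau]]$, with closed fiber $B$ and Kodaira--Spencer class $\kappa$, to which $\sigma$ extends. Lift $x,y$ to eigenfunctions of $\sigma$ which cut out its unit section.

Fix a positive multiple $e$ of $5$ such that $eE'$ is Cartier. Put
$$R:=\bC[[\pi]]\subset\tR:=\bC[[t]],\qquad\pi=t^6,\qquad\tau=\pi^e,$$
and let $\tK$ be the fraction field of $\tR$. Let $\cB$ be the pullback of the abelian scheme to $\tR$. Let $\gamma$ be its automorphism given by $\sigma$ and $\gamma^*t=\zeta t$. We define $A:=\cB_\tK/\langle\gamma\rangle$. This is an abelian surface over $K=\bC((\pi))$.

We use two $\gamma$-invariant valuations of the function field of $\cB$. Let $w$ be the order along $B$. Let $v$ be the monomial valuation at the origin of $B$ with $v(t)=v(x)=1$ and $v(y)=5$. The next lemma can also be deduced from \cite{Edixhoven}.

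\begin{lemma}\label{lemma:Neron}
The closed fiber of the N\'eron model $\cG$ of $A$ is irreducible. The order along it is the restriction of $v/6$ to the function field of $A$.
\end{lemma}

\begin{proof}
Adjoin $x/t$ and $y/t^5$ to the ring of a small $\gamma$-stable affine neighborhood of the origin in $\cB$. This gives a smooth $\tR$-scheme with closed fiber $\bA^2$, and $v$ is the order along that fiber. The two new coordinates are $\gamma$-invariant. So the quotient $\cH$ by $\gamma$ is smooth over $R$, with $\cH_0=\bA^2$, and $\cH_K$ is open in $A$. The N\'eron mapping property gives a birational morphism $\cH\to\cG$.

A point of $A(K)$ is a $\gamma$-equivariant section of $\cB$. It passes through the unique fixed point $0$, and its coordinates satisfy $x\in tR$ and $y\in t^5R$. So $\cH(R)\to\cG(R)$ is surjective. By Hensel's lemma $\cH_0\to\cG_0$ is surjective. Hence $\cG_0$ is irreducible, and the local rings at the generic points of $\cH_0$ and $\cG_0$ coincide.
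\end{proof}

For a divisor $D$ on $A$ or on $A_\tK$, let $\bar D$ be the closure of $D_\tK$ in $\cB$. Let $\delta(D)\in\bZ$ be the value of $v$ on a local equation of $\bar D$. For a rational function $f$ we have
\begin{equation}\label{eq:delta}
\delta(\op{div}f)=v(f)-w(f).
\end{equation}

\begin{lemma}\label{lemma:better}
For every effective divisor $D\neq0$ on $A$, there are $m\geq1$ and $D'\in|mD|$ such that $\delta(D')>m\delta(D)$.
\end{lemma}

\begin{proof}
The class of $\bar D_{|B}$ is $\sigma$-invariant. The family $\cB$ is constant modulo $t^{6e}$, and its deformation to the next order is given by $\kappa$. Since the class extends to $\cB$, it is annihilated by $\kappa$. So it equals $cL_0$ for a positive rational number $c$. In particular $\bar D$ is ample.

By Lemma~\ref{lemma:threshold}~(1), we have $\delta(D)\leq\op{ord}_E(\bar D_{|B})\leq c\mu$. Since $\mu$ is irrational, there is a rational number $\lambda$ with
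$$\epsilon<\lambda<\mu,\qquad c\lambda>\delta(D).$$

Let $\cX$ be the blowing-up of $\cB$ along $(x^5,y)$. Modulo $t^e$ it is the constant family with fiber $X$. Let $\fa\supset\fa'$ be the ideals of $\cO_\cX$ which contain $t^e$ and reduce modulo $t^e$ to the pullbacks of $\cO_X(-eE)$ and $\cO_X(-eE')$. Thus $\fa$ is generated by $t^e$ and $(x^5,y)^{e/5}$, so that
$$v(\fa')\geq v(\fa)=e,\qquad w(\fa)=w(\fa')=0.$$
Let $W$ be the blowing-up of $\cX$ along $\fa\fa'$. Write $\fa\cO_W=\cO(-F)$ and $\fa'\cO_W=\cO(-F')$. We claim that
$$N:=\bar D-\frac ce\bigl(\epsilon F+(\lambda-\epsilon)F'\bigr)$$
is nef on $W_0$, where $\bar D$ also denotes its pullback to $W$.

Let $C\subset W_0$ be an integral curve. Regard $t^e$ as a global section of $\cO(-F)$. If it is not identically zero on $C$, then $F\cdot C\leq0$. Otherwise $\cO(-F)_{|C}$ is a quotient of the pullback of $\fa/(t^e)$. That pullback is invertible, so $F\cdot C=eE\cdot C$. The same alternative holds for $F'$ and $E'$. Moreover, if the section of $\cO(-F')$ vanishes on $C$, then so does the section of $\cO(-F)$, since $\fa'\subset\fa$. Hence $(N\cdot C)/c$ is at least the degree on $C$ of one of the three classes
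$$L_0,\qquad L_0-\epsilon E,\qquad L_0-\epsilon E-(\lambda-\epsilon)E'.$$
They are nef by Lemma~\ref{lemma:threshold}~(2), which proves the claim.

Choose $m_0\geq1$ and an effective combination $F''$ of the exceptional divisors of the two blowings-up such that $m_0\bar D-F''$ is ample on $W$. For each $j\geq1$, the $\bQ$-divisor $jN+m_0\bar D-F''$ is ample. So a suitable multiple, say the $r$-th, has a section which does not vanish at the generic point of $B$. This section gives a divisor $D''\in|r(j+m_0)D_\tK|$ with $\delta(D'')\geq rjc\lambda$. For $j$ large this exceeds $r(j+m_0)\delta(D)$. The sum of the six conjugates of $D''$ is the required divisor $D'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}
First let $g=2$, and take $A$ as above. Suppose that $P$ is an integral proper $R$-scheme containing $\cG$ as an open subscheme with complement of codimension at least two. After normalization we may assume $P$ normal. Then $P_K=A$, and $\cG_0$ is dense in $P_0$. By Lemma~\ref{lemma:Neron}, $P_0$ is irreducible.

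By properness, $w$ has a center on $P_0$. Let $U$ be an affine open neighborhood of this center. The complement of $U_K$ in $A$ is a nonzero reduced divisor $D$. Let $D'=mD+\op{div}f$ be any member of $|mD|$. By Lemma~\ref{lemma:Neron}, we can multiply $f$ by a power of $\pi$ so that $v(f)=0$. Then $f$ has no pole on the normal scheme $U$. Hence it is regular there, and $w(f)\geq0$. By \eqref{eq:delta}, $\delta(D')\leq m\delta(D)$. This contradicts Lemma~\ref{lemma:better}.

For $g>2$, let $B_2$ be a complex abelian variety of dimension $g-2$, and consider $A\times B_{2,K}$. Its N\'eron model is $\cG\times B_2$. Define $v$, $w$ and $\delta$ on $\cB\times B_2$ in the same way, over the generic point of $B_2$. The preceding argument gives a divisor $D$ with affine complement such that $\delta(D')\leq m\delta(D)$ for all $m$ and all $D'\in|mD|$.

Inertia acts on the rational Tate module of $A$ through $\sigma^{\pm1}$, which does not have the eigenvalue $1$. So $A$ has no nonzero homomorphism to the dual of $B_{2,K}$. Consequently $D$ is linearly equivalent to $p_1^*D_1+p_2^*D_2$, where $D_2$ is effective and $D_1\neq0$ is the restriction of $D$ to $A\times\{b\}$ for a general $b\in B_2(\bC)$. Restriction to a general $b$ does not decrease $\delta$, so $\delta(D)\leq\delta(D_1)$. Take $D_1'\in|mD_1|$ as in Lemma~\ref{lemma:better}. Then $D':=p_1^*D_1'+mp_2^*D_2$ lies in $|mD|$, and
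$$\delta(D')=\delta(D_1')>m\delta(D).$$
This contradiction proves the theorem.\qed

\begin{thebibliography}{Mum72}

\bibitem[Ale02]{Alexeev} V.~Alexeev, Complete moduli in the presence of semiabelian group action, Ann. of Math. {\bf 155} (2002), 611--708.

\bibitem[Bau99]{Bauer} T.~Bauer, Seshadri constants on algebraic surfaces, Math. Ann. {\bf 313} (1999), 547--583.

\bibitem[BS17]{BS} A.~Bellardini and A.~Smeets, Logarithmic good reduction of abelian varieties, Math. Ann. {\bf 369} (2017), 1435--1442.

\bibitem[BL91]{BL} S.~Bosch and W.~L\"utkebohmert, Degenerating abelian varieties, Topology {\bf 30} (1991), 653--698.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, N\'eron models, Springer, 1990.

\bibitem[BX96]{BX} S.~Bosch and X.~Xarles, Component groups of N\'eron models via rigid uniformization, Math. Ann. {\bf 306} (1996), 459--486.

\bibitem[Bri10]{Brion} M.~Brion, Some basic results on actions of nonaffine algebraic groups, in: Symmetry and spaces, Progr. Math. {\bf 278}, Birkh\"auser, 2010, 1--20.

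\bibitem[\v{C}es21]{Ces} K.~\v{C}esnavi\v{c}ius, Macaulayfication of Noetherian schemes, Duke Math. J. {\bf 170} (2021), 1419--1455.

\bibitem[Cut86]{Cutkosky} S.~D.~Cutkosky, Zariski decomposition of divisors on algebraic varieties, Duke Math. J. {\bf 53} (1986), 149--156.

\bibitem[Edi92]{Edixhoven} B.~Edixhoven, N\'eron models and tame ramification, Compositio Math. {\bf 81} (1992), 291--306.

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai, Degeneration of abelian varieties, Springer, 1990.

\bibitem[Hoc72]{Hochster} M.~Hochster, Rings of invariants of tori, Cohen--Macaulay rings generated by monomials, and polytopes, Ann. of Math. {\bf 96} (1972), 318--337.

\bibitem[ILO14]{ILO} L.~Illusie, Y.~Laszlo and F.~Orgogozo (eds.), Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents, Ast\'erisque {\bf 363--364} (2014).

\bibitem[Kaw00]{Kawasaki} T.~Kawasaki, On Macaulayfication of Noetherian schemes, Trans. Amer. Math. Soc. {\bf 352} (2000), 2517--2552.

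\bibitem[Kol25]{Kollar} J.~Koll\'ar, N\'eron models, minimal models, and birational group actions, arXiv:2502.13800.

\bibitem[K\"un98]{K98} K.~K\"unnemann, Projective regular models for abelian varieties, semistable reduction, and the height pairing, Duke Math. J. {\bf 95} (1998), 161--212.

\bibitem[Lan83]{Lang} S.~Lang, Fundamentals of Diophantine geometry, Springer, 1983.

\bibitem[Mac26]{MacB} E.~MacBrough, Normal Macaulayfication, arXiv:2611.35647.

\bibitem[MN22]{MN} K.~Mitsui and I.~Nakamura, Relative compactification of semiabelian N\'eron models, I, arXiv:2201.08113.

\bibitem[MB85]{MB} L.~Moret-Bailly, Pinceaux de vari\'et\'es ab\'eliennes, Ast\'erisque {\bf 129} (1985).

\bibitem[Mum66]{Mum66} D.~Mumford, On the equations defining abelian varieties I, Invent. Math. {\bf 1} (1966), 287--354.

\bibitem[Mum72]{Mum72} D.~Mumford, An analytic construction of degenerating abelian varieties over complete rings, Compositio Math. {\bf 24} (1972), 239--272.

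\bibitem[Nak24]{N24} I.~Nakamura, Relative compactification of semiabelian N\'eron models, II, arXiv:2405.09172.

\bibitem[P\'ep13]{Pepin} C.~P\'epin, Mod\`eles semi-factoriels et mod\`eles de N\'eron, Math. Ann. {\bf 355} (2013), 147--185.

\bibitem[Sak84]{Sakai} F.~Sakai, Weil divisors on normal surfaces, Duke Math. J. {\bf 51} (1984), 877--887.

\bibitem[Tem12]{Temkin} M.~Temkin, Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case, Duke Math. J. {\bf 161} (2012), 2207--2254.

\end{thebibliography}

\end{document}
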